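\documentclass[11pt,letterpaper]{article}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\remark}[1][Remark]{\vspace{1ex}\noindent\textbf{#1: }}
\newcommand{\bpf}[1][Proof]{{\noindent{\sc #1: }}}
\newcommand{\epf}{\hspace{4ex}$\Box$\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathsf E}
\newcommand{\PP}{\mathsf P}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\TV}{{\rm TV}}
\newcommand{\CM}{{\rm CM}}

\title{Total Variation Mixing for the Three Dimensional Primitive Equations Driven by Finitely Many Brownian Motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
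We consider the three dimensional viscous primitive equations with a steady analytic force and a finite dimensional white noise. Assuming that the noise acts on eleven given Fourier modes, we prove that there is a unique invariant measure and that it attracts every solution exponentially fast in total variation. The viscosity, the diffusivity and the sizes of the forces are arbitrary. No moment bounds on the linearized flow are needed, because we show that two nearby solutions can be made to meet in finite time.
\end{abstract}

\section{Introduction}

We study the long time statistics of the primitive equations of the ocean and the atmosphere under a random force which is white in time and finite dimensional in space. On the torus $\T^3=(\R/2\pi\Z)^3$, with horizontal coordinates $x=(x_1,x_2)$ and vertical coordinate $z$, the equations are
\begin{equation}\label{PE}
\begin{aligned}
dv+(v\cdot\nabla v+w\partial_zv+\Omega v^\perp+\nabla p-\nu\Delta v)\,dt&=f^v\,dt+\sum_{j=1}^de_j^v\,dW_j,\\
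d\theta+(v\cdot\nabla\theta+w\partial_z\theta-\kappa\Delta\theta)\,dt&=f^\theta\,dt+\sum_{j=1}^de_j^\theta\,dW_j,\\
\partial_zp=\theta,\qquad \dv v+\partial_zw&=0 .
\end{aligned}
\end{equation}
Here $v\in\R^2$ and $w\in\R$ are the horizontal and vertical velocities, $\theta$ is the temperature, $p$ is the pressure and $v^\perp=(-v_2,v_1)$. The operators $\nabla$ and $\dv$ are horizontal, while $\Delta$ is the full Laplacian. The constants $\nu,\kappa>0$ and $\Omega\in\R$ are arbitrary, and $W$ is a standard $d$-dimensional Wiener process. As usual $v,p$ are even in $z$ and $w,\theta$ are odd. This describes the layer $0<z<\pi$ with $\partial_zv=w=\theta=0$ on its boundary.

Global regularity for the deterministic equations was proved in \cite{CT07} and extended to white forcing in \cite{GH09,DGTZ12}. Invariant measures were constructed in \cite{GKVZ14}, where their uniqueness was left open. Uniqueness has been obtained in two situations. In \cite{DZZ15} the noise is white and acts on all of the infinitely many modes. In \cite{Chu14,Bou22,BGN23} the noise is bounded, so that solutions stay in a bounded set of smooth functions. The closest of these works is \cite{BGN23}, which proves exponential mixing in the dual-Lipschitz distance for a bounded force acting on finitely many temperature modes. As far as we know, the case of a finite dimensional white noise has remained open, however many modes are forced. We settle it here for the periodic problem.

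For the two dimensional Navier--Stokes equations this case is classical. One compares two solutions by shifting the noise so as to act on the large scales, and leaves the small scales to the dissipation. This was done in \cite{EMS01,BKL01,BM05} when all unstable modes are forced and in \cite{HM06,HM11} under a bracket condition; see \cite{LL26} for a recent result on wave equations. In these arguments the solutions approach each other over an infinite time interval, so the growth rate of the linearized flow must be controlled on average. For \eqref{PE} the known bounds on this rate involve powers of Sobolev norms for which only logarithmic moments are available \cite{GKVZ14}.

We avoid the difficulty by making the solutions meet in a short time. The main estimate says that, along most paths of the noise, the modes of frequency at most $N$ in an infinitesimal perturbation can be cancelled, up to an error $e^{-N}$, by a shift of size $e^{CN\log N}$. The remaining modes decay by a factor $e^{-cN}$ in time $N^{-1/2}$. We repeat this step with increasing $N$, in the manner of the Lebeau--Robbiano method \cite{LR95}, and both the times and the costs are summable.

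Several other ingredients are borrowed. The use of constant brackets goes back to \cite{EM01}, and the regularized least squares control to \cite{HM06}. Nonlinear finite dimensional shifts of the noise are used in \cite{Shi15,KNS20}. Estimating the Malliavin matrix through small time expansions is an idea of \cite{KS85}, propagation of smallness is used for observability in \cite{AEWZ14}, and the determinant argument of Section~\ref{sec:control} is familiar from least squares estimation \cite{LW82}.

After stating the results, we deduce mixing from the continuity of the transition probabilities in total variation. We then reduce this continuity to a control problem for the linearized equation, which is solved in the last section.

\section{Definitions and Main Results}

\remark[Phase Space] Let $H$ be the space of square integrable fields $u=(v,\theta)$ with the above parities such that $\int v=0$ and $\dv\bar v=0$, where the bar denotes the average in $z$. Let $\Pi$ be the orthogonal projection onto $H$. On fields with the right parities it changes only $\bar v$. We put $|D|=(-\Delta)^{1/2}$ and $\|u\|_s=\||D|^su\|_{L^2}$. The \textsc{phase space} is $X=\{u\in H:\|u\|_3<\infty\}$, and its norm and inner product are written $\|\cdot\|$ and $\ip\cdot\cdot$. We also use the analytic norms $\|u\|_{(\rho)}=\|e^{\rho|D|}u\|$ and the projection $\Pi_n$ onto the frequencies of length at most $n$.

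Let $\partial_z^{-1}$ be the antiderivative with zero vertical average, so that $w=-\partial_z^{-1}\dv v$. Define
\begin{gather*}
Au=(-\nu\Delta v,-\kappa\Delta\theta),\qquad Ru=\Pi(\Omega v^\perp+\nabla\partial_z^{-1}\theta,\,0),\\
B(u,\tilde u)=\Pi(v\cdot\nabla\tilde u+w\partial_z\tilde u),\qquad L_u\xi=B(u,\xi)+B(\xi,u).
\end{gather*}
Since $H^2(\T^3)$ is an algebra,
\begin{equation}\label{bilinear}
\|Ru\|_2\le C\|u\|,\qquad \|B(u,\tilde u)\|_2\le C\|u\|\,\|\tilde u\| .
\end{equation}
With $Qa=\sum_ja_je_j$, the system \eqref{PE} becomes
\begin{equation}\label{sde}
du=F(u)\,dt+Q\,dW,\qquad F(u)=f-Au-Ru-B(u,u).
\end{equation}

\remark[The Forces] Let $\mathcal Z$ consist of the eight velocity fields
\[
l^\perp\cos(l\cdot x),\quad l^\perp\sin(l\cdot x)\quad\text{for }l=(1,0),(0,1),(1,1),\qquad(\cos z,0),\quad(0,\cos z),
\]
taken with zero temperature, and the three temperature fields
\[
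\sin z,\qquad\cos x_1\sin z,\qquad\sin x_1\sin z,
\]
taken with zero velocity. Notice that $B(\phi,\phi)=0$ for every $\phi\in\mathcal Z$. We assume throughout that
\begin{enumerate}
\item $f\in H$ is real analytic, that is, $\|f\|_{(2\rho_0)}<\infty$ for some $\rho_0\in(0,\frac12]$;
\item $e_1,\dots,e_d\in H$ are trigonometric polynomials whose span contains $\mathcal Z$.
\end{enumerate}
For instance, the $e_j$ may be arbitrarily small nonzero multiples of the eleven fields in $\mathcal Z$.

\remark[Solutions] Equation \eqref{sde} is solved path by path, as an equation for $u-QW$. For every $u_0\in X$ and every continuous path $W$ with $W(0)=0$ it has a unique solution in $C([0,\infty);X)$, and $u(t)$ is continuous in $(t,u_0,W)$. We recall the proof in Appendix~\ref{app:global}. The transition probabilities are denoted by $P_t(u_0,\cdot)$, and $\|\mu-\mu'\|_\TV=\sup_S|\mu(S)-\mu'(S)|$.

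\vspace{1ex}
Our main result is the following.

\begin{theorem}\label{thm:mixing}
Equation \eqref{sde} has exactly one invariant probability measure $\mu$ on $X$. It charges every nonempty open set, and there are $C,\gamma>0$ such that
\[
\|P_t(u_0,\cdot)-\mu\|_\TV\le C\,(1+\|u_0\|_0^2)\,e^{-\gamma t}\qquad\text{for all }u_0\in X,\ t\ge0 .
\]
\end{theorem}

It rests on the next theorem, which contains the strong Feller property.

\begin{theorem}\label{thm:feller}
For every $t>0$ the map $u_0\mapsto P_t(u_0,\cdot)$ is continuous on $X$ in total variation.
\end{theorem}

\remark We use the periodic geometry both to compute brackets and to have analytic solutions, and we make no claim about domains with lateral walls. Unlike the bounded noise of \cite{BGN23}, our noise acts on the velocity as well as on the temperature.

\section{Uniqueness of the Invariant Measure}

Besides Theorem~\ref{thm:feller}, the proof of Theorem~\ref{thm:mixing} needs the following lemma.

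\begin{lemma}\label{l:access}
$P_1(u_0,\mathcal U)>0$ for every $u_0\in X$ and every nonempty open $\mathcal U\subset X$.
\end{lemma}

\bpf[Proof of Theorem \ref{thm:mixing}]
We use Harris' theorem in the following form \cite[Theorem 1.5]{HMS11}. Let $V\ge0$ satisfy $P_tV\le Ce^{-ct}V+C$. Suppose that for every $K$ there are $t,\alpha>0$ such that $\|P_t(u,\cdot)-P_t(\tilde u,\cdot)\|_\TV\le1-\alpha$ whenever $V(u),V(\tilde u)\le K$. Then there is a unique invariant probability measure $\mu$, and $\|P_t(u,\cdot)-\mu\|_\TV\le C(1+V(u))e^{-\gamma t}$.

Take $V(u)=\|v\|_0^2+(\nu\kappa)^{-1}\|\theta\|_0^2$. The field $(v,w)$ is divergence free, and $|\int v\cdot\nabla\partial_z^{-1}\theta|\le\|v\|_1\|\theta\|_0$. Hence for all $u,y\in X$
\begin{equation}\label{dissip}
DV(y)\big[Ay+Ry+B(u,y)\big]\ge c\|y\|_1^2 ,
\end{equation}
and It\^o's formula gives $P_tV\le e^{-ct}V+C$.

By Theorem~\ref{thm:feller} there is an open ball $\mathcal U$ such that $\|P_1(u,\cdot)-P_1(\tilde u,\cdot)\|_\TV\le\frac12$ for $u,\tilde u\in\mathcal U$. If $V(u_0)\le K$ and $|W|\le1$ on $[0,1]$, then by Lemma~\ref{l:global} and part 2 of Lemma~\ref{l:short} the point $u(1)$ lies in a compact subset of $X$ which depends only on $K$. The function $P_1(\cdot,\mathcal U)$ is positive and lower semicontinuous, so it is bounded below on this set. Thus $P_2(u_0,\mathcal U)\ge2\alpha$ on $\{V\le K\}$ for some $\alpha>0$, and the hypothesis of Harris' theorem holds with $t=3$. Finally, Lemma~\ref{l:access} shows that $\mu=\mu P_1$ charges every nonempty open set.
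\epf

Both Lemma~\ref{l:access} and Theorem~\ref{thm:feller} depend on the way the nonlinearity spreads the noise. We call
\[
L_{\phi_1}\cdots L_{\phi_r}\phi_0,\qquad \phi_0,\dots,\phi_r\in\mathcal Z,
\]
a \textsc{word} of length $r\ge0$. It is a trigonometric polynomial with frequencies of length at most $2(r+1)$.

\begin{lemma}\label{l:words}
There is a constant $C$ such that, for $n\ge2$, every unit vector of $\Pi_nX$ is a linear combination of words of length at most $Cn$, with coefficients whose absolute values add up to at most $n^{Cn}$.
\end{lemma}

\bpf
We work with complex coefficients and take real parts at the end. For $a\in\mathbb C^2$, $k\in\Z^2$ and $m\ge0$ write
\[
[a,k,m]=(a\,e^{ik\cdot x}\cos mz,\,0),\qquad\{k,m\}=(0,\,e^{ik\cdot x}\sin mz).
\]
Let $l\in\Z^2$ have length one and let $l_0=(1,0)$. The operators
\[
S_l=-iL_{[l^\perp,l,0]},\qquad T_l=-iL_{[l,0,1]},\qquad\Theta=-iL_{\{l_0,1\}}
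\]
are linear combinations of the $L_\phi$, $\phi\in\mathcal Z$. From the definition of $B$,
\begin{align}
S_l[a,k,m]&=\Pi\big[(l^\perp\cdot k)a+(a\cdot l)l^\perp,\ k+l,\ m\big],\label{S1}\\
S_l\{k,m\}&=(l^\perp\cdot k)\{k+l,m\},\label{S2}\\
\Theta[l_0,-l_0,m]&=\tfrac{m+1}{2m}\{0,m+1\}-\tfrac{m-1}{2m}\{0,m-1\},\qquad m\ge1.\label{S3}
\end{align}
On the fields $[k^\perp,k,m]$ and $\{k,m\}$, which have no vertical velocity, $T_l$ is multiplication by $(l\cdot k)\cos z$. We generate the Fourier modes in the following order.
\begin{enumerate}
\item If $l$ is not parallel to $k$, then \eqref{S1} gives
\[
S_l[k^\perp,k,0]=(l^\perp\cdot k)\frac{|k|^2-1}{|k+l|^2}\,[(k+l)^\perp,k+l,0].
\]
So we can step from $k$ to $k+l$ when $|k|>1$. Starting from $\pm(1,1)$, and changing quadrants through $\pm(2,0)$, we obtain every $[k^\perp,k,0]$, $k\ne0$, in $O(|k|)$ steps. In the same way \eqref{S2} produces every $\{k,1\}$, $k\neq0$, from $\{\pm l_0,1\}$.
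\item For $k\ne0$ choose $l$ with $l\cdot k\ne0$. Repeated multiplication by $\cos z$ gives $[k^\perp,k,m]$ and $\{k,m\}$ by induction on $m$.
\item For $k\ne0$ and $m\ge1$ choose $l$ not parallel to $k$. Then
\[
S_l[(k-l)^\perp,k-l,m]=(l^\perp\cdot k)[(k-2l)^\perp,k,m].
\]
Together with $[k^\perp,k,m]$ this gives $[a,k,m]$ for every $a$.
\item For $m\ge1$ we have $S_l[l,-l,m]=[l^\perp,0,m]$. The modes $\{0,m\}$ follow from $\{0,1\}\in\mathcal Z$ and \eqref{S3} by induction on $m$.
\end{enumerate}
A mode of frequency at most $n$ is reached after $O(n)$ operations. Each of them increases the length of the words by at most one and multiplies the sum of the absolute values of the coefficients by at most a fixed power of $n$. There are $O(n^3)$ such modes, and the lemma follows.
\epf

We return to Lemma~\ref{l:access}. The argument is the saturation method of \cite{AS05}, in the form used in \cite{GHM18,BGN23}.

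\bpf[Proof of Lemma \ref{l:access}]
Write $u\rightsquigarrow u'$ if for every $\eps>0$ some path $W$ drives $u$ to within $\eps$ of $u'$ in a time less than $\eps$. This relation is transitive and closed in $u'$. Let $\mathcal K$ be the vector space of trigonometric polynomials $\psi\in H$ such that $u\rightsquigarrow u+\lambda\psi$ for all $u\in X$ and $\lambda\in\R$. Steep linear paths $W$ show that $\mathcal Z\subset\mathcal K$.

We claim that $u\rightsquigarrow u-B(\psi,\psi)$ for $0\ne\psi\in\mathcal K$. Let $u'$ be a trigonometric polynomial close to $u$. On $[0,\lambda^{-2}]$ the function
\[
\hat u(t)=u'+\lambda\psi-\lambda^2tB(\psi,\psi)
\]
satisfies $\|\partial_t\hat u-F(\hat u)\|\le C'\lambda$ for $\lambda\ge1$, with $C'$ depending on $u'$ and $\psi$. Let $y$ be its difference from the noiseless solution started at $u+\lambda\psi$. By \eqref{bilinear},
\[
\tfrac d{dt}\|y\|^2\le C\big(1+\|\hat u\|^2+\|y\|^2\big)\|y\|^2+2C'\lambda\|y\| .
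\]
For large $\lambda$ we have $\|\hat u\|\le2\lambda\|\psi\|$. Therefore $\limsup_{\lambda\to\infty}\|y(\lambda^{-2})\|\le C_\psi\|u-u'\|$, which is as small as we wish. Adding $\lambda\psi$, waiting for the time $\lambda^{-2}$ and subtracting $\lambda\psi$ proves the claim.

Take $\psi=n\phi-\lambda\xi/n$ with $\phi\in\mathcal Z$ and $\xi\in\mathcal K$, and let $n\to\infty$. Since $B(\phi,\phi)=0$, we find that $L_\phi\xi\in\mathcal K$. By Lemma~\ref{l:words} the space $\mathcal K$ is dense, so $u\rightsquigarrow u'$ for all $u,u'\in X$.

Choose a ball $\mathcal U'\subset\mathcal U$ and $s\in(0,1)$ such that noiseless solutions from $\mathcal U'$ stay in $\mathcal U$ up to time $s$. Wait until time $1-s$, drive the solution into $\mathcal U'$ in a time less than $s$, and wait again. This gives a path with $u(1)\in\mathcal U$. The set of such paths is open, so it has positive Wiener measure.
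\epf

\section{Continuity of Transition Probabilities}

From here on only short times matter. We first collect the deterministic estimates and then construct the coupling.

\subsection{Estimates for Short Times}

Let $J_{s,t}$ be the solution operator of the linearized equation $\partial_t\xi=DF(u)\xi$. For a large integer $N$ we also consider the Galerkin system on $X_N=\Pi_{N^2}X$,
\begin{equation}\label{galerkin}
dU=F_N(U)\,dt+Q\,dW,\qquad F_N=\Pi_{N^2}F,\qquad U(0)=\Pi_{N^2}u_0 .
\end{equation}
Its solutions are global by \eqref{dissip}. Its linearization $\J_{s,t}$, unlike $J_{s,t}$, is invertible.

\begin{lemma}\label{l:short}
For every $K$ there are $t_0\in(0,\rho_0]$ and $C$ such that the following holds whenever $0\le s\le t\le t_0$, $0\le\rho\le\rho_0$, $N$ is large and $|W|\le3$ on $[0,t]$.
\begin{enumerate}
\item For $\|u_0\|\le K+1$, the first and second derivatives of $(u_0,W)\mapsto u(t)\in X$ are bounded by $C$. Here paths carry the supremum norm.
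\item If $\|u_0\|_{(\rho)}\le K$, then
\[
\|u(t)\|_{(\rho+t)}\le C,\qquad\|J_{s,t}\|\le C,\qquad\|J_{s,t}\xi\|_{(\rho)}\le C\|\xi\|_{(\rho)},
\]
and the same holds for $U$ and $\J$. Moreover, for $\xi\in X_N$,
\[
\|J_{s,t}\xi-\J_{s,t}\xi\|\le Ce^{-\rho N^2}\|\xi\|_{(\rho)} .
\]
\item If $\|u_0\|_{(\rho)}\le K$ and $t=N^{-1/2}$, then $\|J_{0,t}(1-\Pi_N)\|\le Ce^{-\rho N/2}$.
\end{enumerate}
\end{lemma}

\bpf
We have $\|e^{-tA}\xi\|\le Ct^{-1/2}\|\xi\|_2$. By \eqref{bilinear}, for small $t_0$ the Duhamel formula exhibits $u-QW$ as the fixed point of a uniform contraction of a ball in $C([0,t];X)$. This contraction is a polynomial of degree two in the unknown, $u_0$ and $W$, which gives part 1.

For the rest we use exponential weights as in \cite{FT89}. If $\psi$ is $\rho$-Lipschitz on $[0,\infty)$, then $e^{\psi(|k+k'|)}\le e^{\rho|k|}e^{\psi(|k'|)}$ for $k,k'\in\Z^3$. Write $e^\psi$ for $e^{\psi(|D|)}$. This operator commutes with $R$, and the proof of \eqref{bilinear} by Fourier series gives
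\begin{equation}\label{weighted}
\|e^\psi B(u,\xi)\|_2+\|e^\psi B(\xi,u)\|_2\le C\|u\|_{(\rho)}\|e^\psi\xi\| .
\end{equation}
If $\partial_sy+Ay=G$ and $\partial_s\psi(s,r)\le\frac12\min(\nu,\kappa)r^2+C$, the energy estimate gives
\begin{equation}\label{energy}
\tfrac d{ds}\|e^\psi y\|^2\le C\|e^\psi y\|^2+C\|e^\psi G\|_2^2 .
\end{equation}
The first three bounds in part 2 follow from \eqref{weighted} and \eqref{energy}. For the first take $y=u-QW$ and $\psi=(\rho+s)r$. For the other two apply them to the linearized equation with $\psi=0$ and $\psi=\rho r$. These computations are uniform over Galerkin approximations, which also justifies them.

Next, $\Pi_{N^2}u$ solves \eqref{galerkin} up to the error $\Pi_{N^2}[B(\Pi_{N^2}u,\Pi_{N^2}u)-B(u,u)]$, whose norm $\|\cdot\|_2$ is at most $Ce^{-\rho N^2}$. By \eqref{energy} with $\psi=0$ we get $\|u-U\|\le Ce^{-\rho N^2}$. Consequently $\Pi_{N^2}J_{s,t}\xi$ solves the linearized Galerkin equation up to an error $Ce^{-\rho N^2}\|\xi\|_{(\rho)}$, and the last bound in part 2 follows in the same way.

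For part 3 take
\[
\psi(s,r)=\rho\max\Big(N-r,\ \frac{Ns}{2t}\Big).
\]
It is $\rho$-Lipschitz in $r$. Its derivative in $s$ vanishes for $r<N/2$ and is at most $\rho N^{3/2}$ elsewhere, so \eqref{energy} applies for large $N$. Hence $\|e^{\psi(t,\cdot)}J_{0,t}\xi\|\le C\|e^{\psi(0,\cdot)}\xi\|$. It remains to note that $\psi(0,r)=0$ for $r\ge N$, while $\psi(t,r)\ge\rho N/2$ for all $r$.
\epf

\subsection{Coupling in Finite Time}

Put $\eps_j=\exp(-j^{9/2})$. For a continuous $\varphi:X\to[0,1]$ define
\[
\omega_j\varphi(u)=\sup\{|\varphi(\tilde u)-\varphi(u)|:\|\tilde u-u\|\le\eps_j\},
\]
which is lower semicontinuous. The next lemma says that a distance $\eps_j$ can be reduced to $\eps_{j+1}$ in time $j^{-2}$, with a probability of failure at most $j^{-2}$.

\begin{lemma}\label{l:step}
For every $K$ and $\rho\in(0,\rho_0]$ there is $j_0$ such that
\[
\omega_j(P_{j^{-2}}\varphi)(u_0)\le P_{j^{-2}}(\omega_{j+1}\varphi)(u_0)+j^{-2}
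\]
whenever $j\ge j_0$, $\|u_0\|_{(\rho)}\le K$ and $\varphi:X\to[0,1]$ is continuous.
\end{lemma}

\bpf[Proof of Theorem \ref{thm:feller}]
Fix $u_0$, $t$ and $\alpha>0$. Let $t_0$ and $C$ be given by Lemma~\ref{l:short} with $K=\|u_0\|$. Choose $0<\rho\le\min(t,t_0)/2$ so small that $\PP\{\sup_{[0,2\rho]}|W|>1\}\le\alpha$. Take $j_0$ from Lemma~\ref{l:step} for the pair $C,\rho$, and increase it until $\sum_{j\ge j_0}j^{-2}<\min(\rho,\alpha)$. Set $s_{j_0}=\rho$, $s_{j+1}=s_j+j^{-2}$ and
\[
\Gamma_j=\Big\{\sup_{[0,s_j]}|W|\le1\Big\}.
\]
On $\Gamma_j$ we have $\|u(s_j)\|_{(\rho)}\le C$.

Given a continuous $\varphi:X\to[0,1]$, let $a_j=\E[\omega_j(P_{t-s_j}\varphi)(u(s_j));\Gamma_j]$. Lemma~\ref{l:step} and the Markov property give
\[
a_j\le a_{j+1}+\PP(\Gamma_j\setminus\Gamma_{j+1})+j^{-2}.
\]
The function $P_s\varphi(u)$ is jointly continuous and $u(s_j)$ converges in $X$. So $a_j\to0$ by bounded convergence, and $a_{j_0}\le2\alpha$.

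If $\|\tilde u_0-u_0\|\le\min(1,\eps_{j_0}/C)$, then on $\Gamma_{j_0}$ the solutions from $u_0$ and $\tilde u_0$ are within $\eps_{j_0}$ at time $\rho$. Hence $|P_t\varphi(u_0)-P_t\varphi(\tilde u_0)|\le3\alpha$. This neighborhood does not depend on $\varphi$, and the theorem follows.
\epf

Lemma~\ref{l:step} is in turn a consequence of a linear statement, whose proof occupies the next section. For a path $h$ with $h(0)=0$ let $\|h\|_\CM=\|\dot h\|_{L^2}$ be its Cameron--Martin norm. The derivative of $u(T)$ with respect to $W$ in the direction $h$ is
\[
\A h=\int_0^TJ_{s,T}Q\dot h(s)\,ds .
\]

\begin{lemma}\label{l:linear}
For every $K$ and $\rho\in(0,\rho_0]$ there are $M,c>0$ with the following property. For all large $N$, with $T=N^{-1/2}$, there is a subspace $\mathcal E$ of the Cameron--Martin space on $[0,T]$ with $\dim\mathcal E\le N^{MN}$ such that, if $\|u_0\|_{(\rho)}\le K$ and $\|\zeta\|\le1$, then with probability at least $1-2/N$ we have $\sup_{[0,T]}|W|\le1$ and
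\[
\|J_{0,T}\zeta+\A h\|\le e^{-cN}\quad\text{for some }h\in\mathcal E\text{ with }\|h\|_\CM\le N^{MN}.
\]
\end{lemma}

\bpf[Proof of Lemma \ref{l:step}]
Take $N=j^4$, so that $T=j^{-2}$. Let $\tilde u_0=u_0+\eps_j\zeta$ with $\|\zeta\|\le1$. Restrict $\A$ to $\mathcal E$, put $b=N^{-4MN}$, and let
\[
h_0(W)=-(\A^*\A+b)^{-1}\A^*J_{0,T}\zeta .
\]
This is the minimizer of $\|J_{0,T}\zeta+\A h\|^2+b\|h\|_\CM^2$ over $\mathcal E$. On the event of Lemma~\ref{l:linear} it therefore satisfies $\|J_{0,T}\zeta+\A h_0\|\le2e^{-cN}$.

Let $\chi$ be a Lipschitz function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
\[
h(W)=\eps_j\,\chi\Big(\sup_{[0,T]}|W|\Big)\,h_0(W).
\]
By part 1 of Lemma~\ref{l:short}, the operators $\A$ and $J_{0,T}$ are bounded and Lipschitz in $W$ where $\sup|W|\le2$. So the size and the Lipschitz constant of $h$, as a map into $\mathcal E$, are at most $Cb^{-2}\eps_j$.

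Conditionally on the component of $W$ orthogonal to $\mathcal E$, its component in $\mathcal E$ is a standard Gaussian vector. By Lemma~\ref{l:shift}, the laws of $W+h(W)$ and $W$ are within
\[
CN^{MN}b^{-2}\eps_j\le1/N
\]
in total variation for large $j$, because $N\log N=o(j^{9/2})$.

Let $\tilde u$ be the solution with data $\tilde u_0$ and noise $W+h(W)$. On the event of Lemma~\ref{l:linear}, Taylor's formula gives
\[
\|\tilde u(T)-u(T)\|\le2e^{-cN}\eps_j+Cb^{-4}\eps_j^2\le\eps_{j+1}
\]
for large $j$, because $(j+1)^{9/2}-j^{9/2}=o(N)$. Hence
\[
|P_T\varphi(\tilde u_0)-P_T\varphi(u_0)|\le P_T(\omega_{j+1}\varphi)(u_0)+3/N ,
\]
and we take the supremum over $\tilde u_0$.
\epf

\section{Control of the Linearized Equation}\label{sec:control}

In this section $K$ and $\rho>0$ are fixed, all constants may depend on them, and $N$ is large. We put
\[
\tau=N^{-14},\qquad\delta=N^8\tau=N^{-6},\qquad n=\lceil(1+3/\rho)N\rceil .
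\]
On bounded subsets of $X_N$, and of its complexification,
\begin{equation}\label{FN}
\|F_N\|+\|DF_N\|\le CN^4 .
\end{equation}
Thus, if $\|u_0\|_{(\rho)}\le K$, $s\le\delta$ and $|W|\le1$ on $[0,s]$, then
\begin{equation}\label{inverse}
\|\J_{0,s}\|\le2,\qquad\|\J_{0,s}^{-1}\|\le2,\qquad\|\partial_s\J_{0,s}^{-1}\|\le CN^4 .
\end{equation}

The central step is a lower bound for the Malliavin matrix in one fixed direction. It only needs to hold with probability bounded away from zero.

\begin{lemma}\label{l:direction}
For every $K'$ there are $M_1\ge1$ and $c_1>0$ such that the following holds for large $N$, with $\beta=N^{-M_1N}$. Start the Galerkin system at any $U_0\in X_N$ with $\|U_0\|\le K'$. If $g\in X_N$, $\|g\|\le1$ and $\|\Pi_ng\|\ge e^{-3N}$, then
\[
\PP\Big\{\sum_{j=1}^d\int_0^\tau\ip g{\J_{0,s}^{-1}e_j}^2\,ds\ge\beta\Big\}\ge c_1 .
\]
\end{lemma}

We first show how repeated use of this lemma produces the control.

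\bpf[Proof of Lemma \ref{l:linear}]
Let $K'$ be the bound for $\|U\|$ in Lemma~\ref{l:short}, and take $\beta$ from Lemma~\ref{l:direction}. Put $\zeta_0=\Pi_N\zeta$. For $0\le i\le N^8$ define
\[
G_i=\beta+\int_0^{i\tau}\J_{0,s}^{-1}QQ^*(\J_{0,s}^{-1})^*\,ds,\qquad m_i=\beta\ip{\zeta_0}{G_i^{-1}\zeta_0},
\]
where $G_i$ acts on $X_N$. Completing the square gives
\begin{equation}\label{ls}
m_i=\min_{k\in L^2([0,i\tau];\R^d)}\Big(\Big\|\zeta_0+\int_0^{i\tau}\J_{0,s}^{-1}Qk(s)\,ds\Big\|^2+\beta\|k\|_{L^2}^2\Big).
\end{equation}
In particular $m_i$ is nonincreasing and at most $1$. Call the step $i<N^8$ \textsc{active} if $m_i>e^{-2N}$ and $|W|\le1$ on $[0,i\tau]$.

Suppose that $i$ is active and let $g=\beta G_i^{-1}\zeta_0$. Then
\[
\|g\|\le1,\qquad\ip g{\zeta_0}=m_i>e^{-2N},\qquad\ip g{G_ig}=\beta m_i\le\beta .
\]
The vector $g'=\frac12(\J_{0,i\tau}^{-1})^*g$ has norm at most one by \eqref{inverse}, and it satisfies $\ip{g'}{\J_{0,i\tau}\zeta_0}>\frac12e^{-2N}$. By Lemma~\ref{l:short},
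\[
\|(1-\Pi_n)\J_{0,i\tau}\zeta_0\|\le Ce^{-\rho n}e^{\rho N}\le Ce^{-3N}.
\]
Hence $\|\Pi_ng'\|\ge e^{-3N}$. Since $g'$ is determined by the noise up to time $i\tau$, we may apply Lemma~\ref{l:direction} on the next interval of length $\tau$. With conditional probability at least $c_1$ we obtain
\[
\ip g{(G_{i+1}-G_i)g}=4\sum_j\int_{i\tau}^{(i+1)\tau}\ip{g'}{\J_{i\tau,s}^{-1}e_j}^2\,ds\ge\beta\ge\ip g{G_ig}.
\]
In that case $G_i^{-1/2}G_{i+1}G_i^{-1/2}\ge1$ has an eigenvalue at least $2$, so $\det G_{i+1}\ge2\det G_i$.

Let $I_i$ be the indicator of the event that step $i$ is inactive or at least doubles the determinant. Its conditional expectation given the noise up to time $i\tau$ is at least $c_1$. By Chebyshev's inequality for martingales, $\sum_iI_i\ge c_1N^8/2$ with probability at least $1-1/N$.

On the other hand $G_0=\beta$, and $G_{N^8}\le1$ when $|W|\le1$ on $[0,\delta]$. The number of doublings is then at most
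\[
\dim X_N\cdot\log_2(1/\beta)\le CN^7\log N<c_1N^8/2 .
\]
So with probability at least $1-2/N$ we have $|W|\le1$ on $[0,T]$ and some step is inactive. On this event $m_{N^8}\le e^{-2N}$, and \eqref{ls} provides $k$ with
\[
\|k\|_{L^2}\le\beta^{-1/2},\qquad\Big\|\zeta_0+\int_0^\delta\J_{0,s}^{-1}Qk(s)\,ds\Big\|\le e^{-N}.
\]

Divide $[0,\delta]$ into $\lceil1/\beta\rceil$ equal intervals. Let $\mathcal E$ consist of the paths whose derivative is constant on each of them and zero after $\delta$. Define $h\in\mathcal E$ by letting $\dot h$ be the average of $k$ on each interval. Then $\|h\|_\CM\le\beta^{-1/2}$, and by \eqref{inverse} replacing $k$ by $\dot h$ changes the last integral by at most $CN^4\beta^{1/2}\le e^{-N}$. Applying $\J_{0,T}$, we find
\[
\Big\|\J_{0,T}\zeta_0+\int_0^T\J_{s,T}Q\dot h(s)\,ds\Big\|\le Ce^{-N}.
\]
Parts 2 and 3 of Lemma~\ref{l:short} now give
\[
\|J_{0,T}\zeta+\A h\|\le Ce^{-N}+Ce^{-\rho N^2}\big(e^{\rho N}+\beta^{-1/2}\big)+Ce^{-\rho N/2}\le e^{-cN}.
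\]
This proves the lemma with $M=M_1+1$.
\epf

It remains to prove Lemma~\ref{l:direction}. A word becomes visible when the noise performs a sequence of very short and very strong pulses. Such paths are extremely unlikely. However, the linearized flow is holomorphic in the duration and the strength of the pulses, and this transfers the information to typical paths. We use the following case of the two-constants theorem.

\begin{lemma}\label{l:complex}
There is an absolute constant $c>0$ with the following property. Let $\Psi$ be holomorphic with $|\Psi|\le1$ on the unit bidisc, and let $|\Psi|\le\eta<1$ on at least half of the square $[\frac14,\frac12]^2$. Then the $r$-th Taylor coefficient of $\Psi(0,\cdot)$ at the origin has modulus at most $2^r\eta^c$.
\end{lemma}

\bpf
Let $\psi$ be holomorphic with $|\psi|\le1$ on the unit disc, and let $|\psi|\le\eta$ on a closed set $S\subset[\frac14,\frac12]$ of length at least $\frac1{16}$. The function
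\[
q(\zeta)=\int_S\log\Big|\frac{1-s\zeta}{\zeta-s}\Big|\,ds
\]
is continuous, harmonic off $S$ and zero on the unit circle. It is bounded above by an absolute constant $C$, and below by a positive absolute constant on $|\zeta|\le\frac12$. The maximum principle gives $\log|\psi|\le C^{-1}q\log\eta$. Thus $|\psi|\le\eta^{c'}$ on $|\zeta|\le\frac12$, with $c'>0$ absolute.

By Fubini's theorem, the first coordinates whose sections of $\{|\Psi|\le\eta\}\cap[\frac14,\frac12]^2$ have length at least $\frac1{16}$ form a set of length at least $\frac1{16}$. Applying the preceding bound in the second variable and then in the first, we get $|\Psi|\le\eta^{c'^2}$ on the bidisc of radius $\frac12$. Cauchy's estimate completes the proof.
\epf

\bpf[Proof of Lemma \ref{l:direction}]
Apply Lemma~\ref{l:words} to $\Pi_ng/\|\Pi_ng\|$. It gives a word of length $r\le CN$ with
\[
|\ip g{L_{\phi_1}\cdots L_{\phi_r}\phi_0}|\ge N^{-CN}.
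\]
As $2(r+1)\le N^2$, the word is unchanged when each $L_{\phi_i}$ is replaced by $L_i=\Pi_{N^2}L_{\phi_i}$. For signs $\epsilon_i=\pm1$ consider the coefficient of $\lambda^r$ in
\begin{equation}\label{product}
\ip g{e^{\lambda\epsilon_1L_1}\cdots e^{\lambda\epsilon_rL_r}\phi_0}.
\end{equation}
If we multiply it by $\epsilon_1\cdots\epsilon_r$ and average over the signs, only the term $\ip g{L_1\cdots L_r\phi_0}$ survives. We may therefore fix signs for which this coefficient has modulus at least $N^{-CN}$.

Write $\phi_i=Qa_i$ with $|a_i|\le C$. Let $b_i$ be the tent function on $[\frac{i-1}r,\frac ir]$ with integral one, and put $h=\sum_{i=1}^r\epsilon_ib_ia_i$. Then $|h|\le CN$ and $\|h\|_\CM\le CN^2$. At each time $Qh$ is a multiple of a single element of $\mathcal Z$, so $B(Qh,Qh)=0$.

Fix a continuous path $\omega$ on $[0,1]$ with $\omega(0)=0$ and $|\omega|\le1$. For $\sigma>0$ and $\lambda\in\R$, drive the Galerkin system on $[0,\sigma^2]$ by
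\begin{equation}\label{pulse}
W(\sigma^2t)=\sigma\big(\omega(t)+\lambda\sigma^{-3}h(t)\big),\qquad0\le t\le1 .
\end{equation}
Set $Y(t)=U(\sigma^2t)-\lambda\sigma^{-2}Qh(t)$ and $\mathcal I(t)=\J_{0,\sigma^2t}^{-1}$. Since $F_N$ is quadratic and $B(Qh,Qh)=0$, no negative power of $\sigma$ remains in their equations:
\begin{align*}
Y(t)&=U_0+\sigma Q\omega(t)+\int_0^t\big(\sigma^2F_N(Y)+\lambda DF_N(Y)Qh\big)\,ds,\\
\mathcal I(t)&=1+\int_0^t\mathcal I\,\big(-\sigma^2DF_N(Y)+\lambda\Pi_{N^2}L_{Qh}\big)\,ds .
\end{align*}
These equations make sense for complex parameters. By \eqref{FN}, their Picard iterations converge uniformly for $|\sigma|<N^{-7}$ and $|\lambda|<N^{-24}$, with $\|Y\|\le K'+1$ and $\|\mathcal I\|\le2$. Extending the inner product bilinearly, we see that
\[
\Psi_\omega(\sigma,\lambda)=\ip g{\mathcal I(1)\phi_0}
\]
is holomorphic on this bidisc and bounded by $2\|\phi_0\|$. At $\sigma=0$ it equals \eqref{product}, whatever $\omega$ and $U_0$ are.

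Rescale the bidisc to the unit bidisc. This multiplies the coefficient of $\lambda^r$ by $N^{-24r}\ge N^{-CN}$. Lemma~\ref{l:complex} then gives a constant $M_2$ such that, for every such $\omega$, we have $|\Psi_\omega|>N^{-M_2N}$ on at least half of the rectangle
\[
\sigma\in[\tfrac14N^{-7},\tfrac12N^{-7}],\qquad\lambda\in[\tfrac14N^{-24},\tfrac12N^{-24}].
\]

Now let $\omega$ be a Brownian path. Let $S_\sigma$ be the set of paths $\omega$ for which the noise $W(\sigma^2t)=\sigma\omega(t)$ gives
\begin{equation}\label{seen}
|\ip g{\J_{0,\sigma^2}^{-1}\phi_0}|>N^{-M_2N}.
\end{equation}
By \eqref{pulse} and Fubini's theorem, the average of $\PP\{\omega+\lambda\sigma^{-3}h\in S_\sigma\}$ over the rectangle is at least $c_0=\frac12\PP\{\sup_{[0,1]}|\omega|\le1\}$. On the rectangle $\|\lambda\sigma^{-3}h\|_\CM\le C/N\le1$. The Cameron--Martin formula and the Cauchy--Schwarz inequality therefore give
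\[
\PP\{\omega+\lambda\sigma^{-3}h\in S_\sigma\}^2\le e\,\PP\{\omega\in S_\sigma\}.
\]
By Jensen's inequality, the average of $\PP\{\omega\in S_\sigma\}$ over $\sigma$ is at least $2c_1$, where $c_1=c_0^2/(2e)$.

By Brownian scaling, $\PP\{\omega\in S_\sigma\}$ is the probability of \eqref{seen} for the original noise $W$. Hence, with probability at least $c_1$, inequality \eqref{seen} holds for a fraction at least $c_1$ of the values of $\sigma$. The corresponding times $s=\sigma^2$ lie in $[0,\tau]$ and have measure at least $c_1N^{-14}/8$. Since $\phi_0=Qa_0$, the lemma follows with $M_1=2M_2+1$.
\epf

\appendix

\section{Shifts of a Gaussian Measure}

The following elementary estimate is a Gaussian counterpart of the measure transformation bounds in \cite{Shi15,KNS20}.

\begin{lemma}\label{l:shift}
Let $\xi$ be a standard Gaussian vector in $\R^m$. Let $h:\R^m\to\R^m$ be bounded by $a$ and $a$-Lipschitz, where $a<1$. Then the laws of $\xi$ and $\xi+h(\xi)$ are within $3ma$ in total variation.
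\end{lemma}

\bpf
The map $\Phi(x)=x+h(x)$ is a bi-Lipschitz bijection, and $\det D\Phi\ge(1-a)^m$ almost everywhere. The Gaussian density $\pi$ satisfies $\pi(\Phi(x))\ge\pi(x)e^{-a|x|-a^2/2}$. For a Borel set $S$ the change of variables formula gives
\[
\PP\{\xi\in S\}=\int_{\Phi^{-1}S}\pi(\Phi(x))\det D\Phi(x)\,dx\ge\PP\{\Phi(\xi)\in S\}-a\,\E|\xi|-\frac{a^2}2-ma .
\]
Apply this to $S$ and to its complement.
\epf

\section{Global Solutions}\label{app:global}

We need the regularity theorem of \cite{CT07} for a merely continuous path $W$, with bounds that depend only on the energy. We include the argument, which is short in the periodic case.

\begin{lemma}\label{l:global}
For every $u_0\in X$ and every continuous $W$ with $W(0)=0$, equation \eqref{sde} has a unique solution in $C([0,\infty);X)$, and $u(t)$ is continuous in $(t,u_0,W)$. For $0<s<T$, the quantity $\sup_{[s,T]}\|u\|$ is bounded in terms of $s$, $T$, $\|u_0\|_0$ and $\sup_{[0,T]}|W|$.
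\end{lemma}

\bpf
The contraction argument in Lemma~\ref{l:short} gives local existence, uniqueness and continuous dependence, as long as $\|u\|$ stays finite. It suffices to prove the bound on the interval of existence. Below, ``bounded'' means bounded on every $[s,T]$ in terms of the quantities in the statement. Each use of Gronwall's inequality after the first starts from a time at which the relevant norm is controlled by an earlier integrated bound.

Put $y=u-QW$. By \eqref{dissip},
\[
\tfrac d{dt}V(y)+c\|y\|_1^2\le C(1+V(y)),
\]
so $u$ is bounded in $L^\infty L^2\cap L^2H^1$. The velocity component $\eta$ of $y$ satisfies
\[
\partial_t\eta+(v\cdot\nabla+w\partial_z)\eta-\nu\Delta\eta+\nabla q=G .
\]
Here $G$ is bounded in $L^2L^2$, and $q=q(t,x)$ is the mean zero solution of $-\Delta q=\dv\dv\overline{v\otimes v}$.

Multiply by $|\eta|^2\eta$ and integrate by parts in the pressure term. Using $\|\eta\|_{L^6}^3\le C\|\eta\|_{L^4}\||\eta|^2\|_{H^1}$ for the term with $G$, we get
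\[
\tfrac d{dt}\|\eta\|_{L^4}^4\le C\int q^2|\eta|^2+C(1+\|G\|_{L^2}^2)(1+\|\eta\|_{L^4}^4).
\]
Let $m=(1+\overline{|\eta|^2})^{1/2}$. The Calder\'on--Zygmund and Gagliardo--Nirenberg inequalities on $\T^2$ give
\[
\int q^2|\eta|^2\le C\|m\|_{L^6}^6\le C\|m\|_{L^4}^4\|m\|_{H^1}^2\le C(1+\|\eta\|_{L^4}^4)(1+\|\eta\|_1^2).
\]
Hence $v$ is bounded in $L^\infty L^4$.

Next differentiate in $z$, which removes $q$, and multiply by $\eta_z=\partial_z\eta$. Integrating by parts horizontally in the terms $v_z\cdot\nabla\eta$ and $(\dv v)\eta_z$ gives
\[
\tfrac d{dt}\|\eta_z\|_0^2+\nu\|\eta_z\|_1^2\le C(1+\|\eta_z\|_{L^4})(1+\|\eta_z\|_1)+C\|G\|_{L^2}^2 .
\]
As $\|\eta_z\|_{L^4}\le C\|\eta_z\|_0^{1/4}\|\eta_z\|_1^{3/4}$, we find that $v_z$ is bounded in $L^\infty L^2\cap L^2H^1$.

For mean zero $\varphi$ we have the anisotropic inequalities
\[
\|\varphi\|_{L^2_zL^4_x}^2\le C\|\varphi\|_0\|\varphi\|_1,\qquad
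\|\varphi\|_{L^\infty_zL^4_x}\le C\big(\|\varphi\|_{L^2_zL^4_x}+\|\partial_z\varphi\|_{L^2_zL^4_x}\big).
\]
They imply $\|wv_z\|_{L^2}^2\le C\|v\|_1\|v\|_2\|v_z\|_0\|v_z\|_1$. Also $\|v\cdot\nabla v\|_{L^2}\le C\|v\|_{L^4}\|v\|_1^{1/4}\|v\|_2^{3/4}$. The $H^1$ energy estimate for $\eta$ then shows that $v$ is bounded in $L^\infty H^1\cap L^2H^2$.

The same inequalities give $\|B(u,u)\|_0^2\le C\|v\|_1\|v\|_2\|u\|_1\|u\|_2$, so $u$ is bounded in $L^\infty H^1\cap L^2H^2$ as well. Combined with Leibniz' rule and interpolation, they yield
\[
\|B(u,u)\|_{j-1}^2\le C\|u\|_1\|u\|_2\|u\|_j\|u\|_{j+1},\qquad j=2,3 .
\]
Therefore
\[
\tfrac d{dt}\|y\|_j^2+c\|y\|_{j+1}^2\le C(1+\|u\|_1^2\|u\|_2^2)(1+\|y\|_j^2).
\]
Taking $j=2$ and then $j=3$ completes the proof.
\epf

\end{document}
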